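\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\renewcommand{\Vec}{\operatorname{\mathsf{Vec}}}
\DeclareMathOperator{\Pic}{\mathsf{Pic}}
\DeclareMathOperator{\BrPic}{\mathsf{BrPic}}
\DeclareMathOperator{\Aut}{\mathsf{Aut}}
\DeclareMathOperator{\Inv}{\mathsf{Inv}}
\DeclareMathOperator{\Irr}{\mathsf{Irr}}
\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\End}{\mathsf{End}}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
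\newcommand{\M}{\mathcal{M}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\be}{\mathbf{1}}
\newcommand{\bt}{\boxtimes}
\newcommand{\ot}{\otimes}

\begin{document}
\title[The size of Brauer-Picard groups]{The size of categorical Lagrangian Grassmannians and Brauer-Picard groups of unitary fusion categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a unitary fusion category of dimension $D$ has at most $43\,D^{(\log_2D-1)/2}$ indecomposable module categories, and that its Brauer-Picard group has order at most $43\,D^{2\log_2D-1}$. Both bounds are sharp up to the constant factor. Among unitary fusion categories of dimension at most $2^n$, with $n$ large, both numbers are maximal precisely on the Morita class of the category of $\FF_2^n$-graded vector spaces. The same method gives a quasi-polynomial bound for the number of intermediate subfactors of an irreducible subfactor.
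\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\A$ be a fusion category. Denote by $\LL(\A)$ the set of equivalence classes of indecomposable $\A$-module categories. It is identified with the set of isomorphism classes of Lagrangian algebras in the Drinfeld center $\Z(\A)$ \cite{DMNO}. Following \cite{NR,MN}, we call it the {\em categorical Lagrangian Grassmannian}. It carries an action of the {\em Brauer-Picard group}
\begin{equation}
\label{BrPic iso}
\BrPic(\A)\cong\Aut^{br}(\Z(\A)),
\end{equation}
whose elements are the classes of invertible $\A$-bimodule categories \cite{ENO2}. The Grassmannian controls algebras in $\A$ and fiber functors on $\A$. The group controls graded extensions of $\A$.

Nikshych and Riepel \cite{NR} treated \eqref{BrPic iso} as a categorical orthogonal group. For $\A=\Vec_G$ they expressed its order through its action on Lagrangian subcategories and computed it for several families of groups. Further computations appear in \cite{GS,LP,MN}. The model for this point of view is an Abelian group $G$. For $G=\FF_2^n$ the Brauer-Picard group is $O^+_{2n}(\FF_2)$, and the Grassmannian is the set of maximal isotropic subspaces of the split quadratic form. Their number is
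\begin{equation}
\ell_n:=\prod_{i=0}^{n-1}(1+2^i).
\end{equation}

For a general fusion category, $\LL(\A)$ and $\BrPic(\A)$ are finite by Ocneanu rigidity \cite{ENO1,ENO2}. That argument counts components of algebraic varieties, and we are not aware of any earlier bound that is subexponential in the dimension of $\A$. In this paper we determine how large $\LL(\A)$ and $\BrPic(\A)$ can be when $\A$ is unitary. The answer is that the classical orthogonal geometry over $\FF_2$ is extremal. For a real number $D\geq1$ put
\begin{equation}
\label{def b}
\bb(D):=\prod_{k=1}^\infty\Big(1+\frac{D-1}{2^k-1}\Big).
\end{equation}
One has $\bb(D)\leq 43\,D^{(\log_2D-1)/2}$, see Lemma~\ref{estimates}.

\begin{theorem}
\label{main bound}
Let $\A$ be a unitary fusion category of dimension $D$. Then
\[
|\LL(\A)|\leq\sum_{\M\in\LL(\A)}\frac{D}{|\Aut_\A(\M)|}\leq\bb(D)
\qquad\text{and}\qquad
|\BrPic(\A)|\leq\bb(D^2).
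\]
\end{theorem}

Here $\Aut_\A(\M)$ is the group of isomorphism classes of module autoequivalences of $\M$.

\begin{theorem}
\label{main extremal}
Let $n\geq1$ and let $\A$ be a unitary fusion category of dimension at most $2^n$. Then
\[
|\LL(\A)|\leq 8.3\,\ell_n\qquad\text{and}\qquad|\BrPic(\A)|\leq40\,|O^+_{2n}(\FF_2)|.
\]
If $n\geq250$ then
\[
|\LL(\A)|\leq\ell_n\qquad\text{and}\qquad|\BrPic(\A)|\leq|O^+_{2n}(\FF_2)|,
\]
and each of these is an equality if and only if $\A$ is Morita equivalent to $\Vec_{\FF_2^n}$.
\end{theorem}

These theorems cover all weakly group-theoretical categories, which are unitary by \cite{GHR}, and all fusion categories coming from subfactors. They also cover Galois conjugates of unitary categories, with $D$ the Frobenius-Perron dimension.

There is a parallel counting problem for subfactors. Watatani \cite{W} proved that an irreducible subfactor $N\subset M$ of finite index has finitely many intermediate subfactors. Longo \cite{Lo} gave an explicit bound and asked for a better one. Bakshi, Das, Liu, and Ren \cite{BDLR} obtained the bound $9^{[M:N]}$. Our method replaces this exponential by a quasi-polynomial.

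\begin{theorem}
\label{main subfactor}
Let $N\subset M$ be an irreducible inclusion of $\mathrm{II}_1$ factors of finite index, let $M_1$ be the basic construction, and let $d=\dim(N'\cap M_1)\leq[M:N]$. The number of intermediate subfactors is at most $\bb(d)\leq43\,d^{(\log_2d-1)/2}$.
\end{theorem}

The exponent is optimal up to a factor of $2$, since $\FF_2^n$ has at least $2^{\lfloor n^2/4\rfloor}$ subgroups. For subgroups of finite groups the sharp exponent was found in \cite{BPS}.

For a finite group $G$, bounds of this shape come from the fact that every subgroup has at most $\log_2|G|$ generators. A fusion category has no elements to serve as generators, and we use entropy instead. To each module category we attach a state on a tower of finite-dimensional $C^*$-algebras. These states become orthogonal as one goes up the tower, so the entropy of their mixture eventually bounds the logarithm of their number. On the other hand, all the states satisfy one cubic relation. This relation forces the entropy to grow by at most $\log(1+\frac{D-1}{2^k-1})$ at the $k$th step.

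Several ingredients have precedents. Tensor powers of states attached to subgroups occur in the hidden subgroup problem \cite{EHK}. Quantum subgroups and intermediate subfactors were treated as well separated unit vectors in \cite{BBS,BDLR}. The weights $1/|\Aut_\A(\M)|$, and asymptotic orthogonality as in Proposition~\ref{overlap}, appear for boundary states of topological field theories in \cite{Ba}.

The paper has the following structure.

Section~\ref{entropy section} contains the entropy inequality and numerical estimates. In Section~\ref{unitary section} we recall facts about unitary fusion categories and their module categories.

In Section~\ref{Theta section} we construct an object of $\A\bt\A$ which is central up to the exchange of factors, and we prove the cubic relation (Lemma~\ref{cubic}). The tower of algebras and the states are introduced in Section~\ref{states section}.

Theorems~\ref{main bound} and~\ref{main extremal} are proved in Section~\ref{Grassmannian section} for Grassmannians and in Section~\ref{BrPic section} for Brauer-Picard groups. Theorem~\ref{main subfactor} is proved in Section~\ref{subfactor section}, which is independent of Sections~\ref{Theta section}--\ref{BrPic section}. Section~\ref{examples section} gives applications to algebras, tensor functors, and extensions.

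\section{Conventions and notation}

The ground field is $\mathbb{C}$. Module categories are finite and semisimple. For the general theory of fusion categories see \cite{ENO1,ENO2,O}. We suppress associativity and unit constraints, and we sometimes write $XY$ for $X\ot Y$.

For a semisimple category $\M$ we let $\Irr(\M)$ be a set of representatives of its simple objects. For a fusion category $\A$ we let $\Inv(\A)$ be the group of isomorphism classes of invertible objects.

In a $C^*$-category the adjoint of a morphism $f$ is denoted by $f^\dagger$. We call $f$ an {\em isometry} if $f^\dagger f=\id$. The {\em support} of a positive element of a finite-dimensional $C^*$-algebra is the sum of its spectral projections for non-zero eigenvalues. The logarithm of such an element is taken on its support.

\section{Some facts about entropy}
\label{entropy section}

Let $\mathbb{C}=E_0\subset E_1\subset\cdots$ be unital inclusions of finite-dimensional $C^*$-algebras. Let $\Tr_k$ be a faithful positive trace on $E_k$, with $\Tr_0(1)=1$. The traces need not be compatible with the inclusions. Let $\omega$ be a state on $\bigcup_kE_k$. Its {\em density} $\rho_k\in E_k$ is defined by $\omega(Z)=\Tr_k(\rho_kZ)$ for $Z\in E_k$. Let $\Pi_k$ be the support of $\rho_k$.

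\begin{proposition}
\label{entropy}
For every $n$ we have
\[
\frac{1}{\Tr_n(\rho_n^2)}\leq\prod_{k=0}^{n-1}\Tr_{k+1}(\Pi_{k+1}\rho_k).
\]
\end{proposition}
\begin{proof}
We combine two standard inequalities of quantum information theory, using the distributions of \cite{NS}. Put $h_k=-\omega(\log\rho_k)$, so that $h_0=0$. Since $\omega(1-\Pi_k)=0$, we have $\Pi_{k+1}\leq\Pi_k$.

Let $\rho_{k+1}=\sum_a\lambda_aP_a$ and $\rho_k=\sum_b\nu_bQ_b$ be the spectral decompositions, with all $\lambda_a,\nu_b>0$. The numbers $\lambda_a\Tr_{k+1}(P_aQ_b)$ are non-negative and add up to $1$. By concavity of the logarithm,
\begin{align*}
h_{k+1}-h_k&=\sum_{a,b}\lambda_a\Tr_{k+1}(P_aQ_b)\log\frac{\nu_b}{\lambda_a}\\
&\leq\log\sum_{a,b}\nu_b\Tr_{k+1}(P_aQ_b)=\log\Tr_{k+1}(\Pi_{k+1}\rho_k).
\end{align*}
Concavity also gives $h_n\geq-\log\omega(\rho_n)=-\log\Tr_n(\rho_n^2)$. The result follows by summing over $k$.
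\end{proof}

We will need some estimates for the product \eqref{def b}. Its factors satisfy
\begin{equation}
\label{factor}
1+\frac{D-1}{2^k-1}\leq\frac{1+2^{-k}D}{1-2^{-k}}.
\end{equation}

\begin{lemma}
\label{estimates}
Let $n\geq1$ be an integer and let $D\geq1$. Then
\begin{enumerate}
\item[(i)] $\bb(2^n)\leq\prod_{k\geq1}\frac{1+2^{n-k}}{1-2^{-k}}<8.3\,\ell_n$,
\item[(ii)] $8.3\,\ell_{2n}<40\,|O^+_{2n}(\FF_2)|$,
\item[(iii)] $\bb(D)\leq43\,D^{(\log_2D-1)/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $c_\pm=\prod_{k\geq1}(1\pm2^{-k})$. Then $c_+=2.3842\ldots$ and $c_-=0.2887\ldots$. The product in (i) equals $(c_+/c_-)\,\ell_n$, which proves (i).

For (ii) use $\ell_{2n}\leq2c_+\,2^{2n^2-n}$ and
\[
|O^+_{2n}(\FF_2)|=2^{2n^2-n+1}(1-2^{-n})\prod_{i=1}^{n-1}(1-4^{-i})\geq2^{2n^2-n}.
\]

For (iii) write $t=\log_2D=r+\theta$, where $r$ is an integer and $0\leq\theta<1$. Then $\sum_{k=1}^r(t-k)=\frac{t(t-1)}2+\frac{\theta(1-\theta)}2$. Therefore
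\[
\prod_{k\geq1}(1+2^{t-k})\leq2^{\frac{t(t-1)}2+\frac18}\prod_{i\geq0}(1+2^{-\theta-i})\prod_{i\geq1}(1+2^{\theta-i}).
\]
The last two products together form a log-convex function of $\theta$, equal to $2c_+^2$ at $\theta=0$ and at $\theta=1$. It remains to note that $2^{9/8}c_+^2/c_-<43$.
\end{proof}

\section{Unitary fusion categories and their module categories}
\label{unitary section}

Let $\A$ be a unitary fusion category of dimension $D$, and let $\M_i$, $i\in I$, represent the elements of the finite set $\LL(\A)$. Each $\M_i$ is the category of modules over a connected separable algebra in $\A$ \cite{O}. Every such algebra is isomorphic to a Q-system \cite{CGGH}. Choose Q-systems $Q_i$ in this way, and let $\A_{ij}$ be the $C^*$-category of $Q_i$-$Q_j$-bimodules in $\A$.

The relative tensor products $\A_{ij}\times\A_{jl}\to\A_{il}$ make $\bigoplus_{i,j}\A_{ij}$ a unitary multi-fusion category. All its components are non-zero, and the unit $\be_i\in\A_{ii}$ is simple. Objects of $\A_{ij}$ correspond to module functors $\M_i\to\M_j$. In particular, each $\A_{ii}$ is Morita equivalent to $\A$.

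We use standard solutions of the conjugate equations \cite{LR}. Thus $X\in\A_{ij}$ has a dual $\bar X\in\A_{ji}$ and morphisms
\[
\ev_X:\bar X\ot X\to\be_j,\qquad\coev_X:\be_i\to X\ot\bar X
\]
satisfying the zigzag identities and $\ev_X\ev_X^\dagger=d_X$, $\coev_X^\dagger\coev_X=d_X$. The morphisms $\coev_X^\dagger$ and $\ev_X^\dagger$ exhibit $X$ as the dual of $\bar X$. The dimension $d_X$ is additive and multiplicative. For simple $X$ one has $d_X\geq1$, with equality if and only if $X$ is invertible. Hence
\begin{equation}
\label{invertibles}
|\{m\in\Irr(\A_{ij})\mid d_m=1\}|=\delta_{ij}\,a_i,\qquad\text{where }a_i:=|\Aut_\A(\M_i)|.
\end{equation}

The left and right traces of an endomorphism are equal scalars, denoted by $\Tr$. We give all $\Hom$ spaces the inner product $\Tr(f^\dagger g)$ and write $\|f\|^2=\Tr(f^\dagger f)$. The Frobenius reciprocity isomorphisms, which we call {\em rotations}, are unitary. The partial trace of $f:Y\ot X\to Y'\ot X$ is
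\[
\Tr_X(f)=(\id_{Y'}\ot\coev_X^\dagger)(f\ot\id_{\bar X})(\id_Y\ot\coev_X):Y\to Y'.
\]

For $V\in\A_{ij}$, Frobenius reciprocity gives the following identity in the Grothendieck group:
\begin{equation}
\label{regular}
[V]\cdot\sum_{X\in\Irr(\A_{jl})}d_X[X]=d_V\sum_{Y\in\Irr(\A_{il})}d_Y[Y].
\end{equation}
Taking dimensions and duals, we get $\sum_{X\in\Irr(\A_{ij})}d_X^2=D$ for all $i,j$.

\begin{definition}
The {\em mass} of $\A$ is $\mu(\A)=\sum_{i\in I}D/a_i$.
\end{definition}

Since $a_i\leq D$, we have $|\LL(\A)|\leq\mu(\A)$.

Put $\B_{ij}=\A_{ij}\bt\A_{ij}$. These categories also form a unitary multi-fusion category. They satisfy \eqref{regular}, and each has dimension $D^2$. Let $s$ be the tensor autoequivalence that exchanges the factors, $s(m\bt n)=n\bt m$.

\section{A twisted central object}
\label{Theta section}

For $i\in I$ define
\begin{equation}
\Theta_i=\bigoplus_{x\in\Irr(\A_{ii})}\Theta(x)\in\B_{ii},\qquad\Theta(x)=x\bt\bar x.
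\end{equation}
This object has dimension $D$. The summand $\Theta(x)$ depends only on the isomorphism class of $x$: a unitary $u:x\to x'$ induces a unitary $\bar u:\bar x\to\bar x'$, and $u\bt\bar u$ is independent of $u$. In particular, we may write $\Theta(\bar x)=\bar x\bt x$.

Let $v_i:\be_i\bt\be_i\to\Theta_i$ be the inclusion of $\Theta(\be_i)$. Let $\Theta_i^\circ$ be the sum of the remaining summands.

Note that $\Theta_i$ lies in $\A_{ii}\bt\A_{ii}$, whereas the Longo-Rehren algebra lies in $\A_{ii}\bt\A_{ii}^{\mathrm{op}}$. The next result says that $\Theta_i$ belongs to the twisted sector for the exchange of factors, cf.\ \cite{BFRS}.

\begin{proposition}
\label{half braiding}
There are unitary isomorphisms
\[
\beta_U:s(U)\ot\Theta_j\xrightarrow{\sim}\Theta_i\ot U,\qquad U\in\B_{ij},
\]
which are natural in $U$, equal the identity on unit objects, and satisfy
\begin{equation}
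\label{multiplicative}
\beta_{U\ot V}=(\beta_U\ot\id_V)(\id_{s(U)}\ot\beta_V).
\end{equation}
\end{proposition}
\begin{proof}
Let $a,b\in\A_{hi}$, $c,e\in\A_{ij}$, and $p,q\in\A_{hj}$. We have
\[
\Hom\big((a\bt b)\,\Theta_i\,(c\bt e),\,p\bt q\big)=\bigoplus_{x\in\Irr(\A_{ii})}\Hom(axc,\,p)\ot\Hom(b\bar xe,\,q).
\]
For $g:b\bar xe\to q$ let $g^\flat:e\bar qb\to x$ be its rotation. Define a map $\Psi$ from the above space to $\Hom(ae\bar qbc,\,p)$ by
\[
\Psi(f\bt g)=\sqrt{d_x}\;f\circ(\id_a\ot g^\flat\ot\id_c).
\]
As $x$ varies and $g$ runs through an orthonormal basis, the adjoints of the morphisms $\sqrt{d_x}\,g^\flat$ are isometries decomposing $e\bar qb$ into simple summands. Hence $\Psi$ is unitary. It is natural in all the variables.

Let $m,n\in\A_{ij}$. Then $\Psi$ identifies both
\[
\Hom\big(\Theta_i\,(m\bt n),\,p\bt q\big)\quad\text{and}\quad\Hom\big((n\bt m)\,\Theta_j,\,p\bt q\big)
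\]
with $\Hom(n\bar qm,\,p)$. By the Yoneda lemma there is a unique morphism $\beta_{m\bt n}$ such that $\Psi(\phi\circ\beta_{m\bt n})=\Psi(\phi)$ for all $\phi$. It is unitary and natural in $m,n$, so it extends additively to all $U$. It is the identity for $m=n=\be_i$.

More generally, we have
\begin{equation}
\label{Psi general}
\Psi\big(\phi\circ(\id_{a\bt b}\ot\beta_{m\bt n}\ot\id_{c\bt e})\big)=\Psi(\phi)\quad\text{in }\Hom(ane\bar qbmc,\,p)
\end{equation}
for every $\phi:(a\bt b)\,\Theta_i\,(mc\bt ne)\to p\bt q$. Indeed, rotate the outer factors $a,b,c,e$ into the target. This replaces $p$ by $\bar ap\bar c$ and $q$ by $\bar bq\bar e$. It does not change the morphisms $g^\flat$, since the dual of $\bar bq\bar e$ is $e\bar qb$. So it commutes with $\Psi$ and turns \eqref{Psi general} into the definition of $\beta_{m\bt n}$.

By \eqref{Psi general}, precomposition with either side of \eqref{multiplicative} leaves $\Psi$ unchanged. Hence the two sides are equal.
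\end{proof}

For $U\in\B_{ij}$ put
\begin{equation}
\eta_U=(\id_{s(U)}\ot v_j^\dagger)\,\beta_U^\dagger:\Theta_i\ot U\to s(U).
\end{equation}
For $\alpha:x\ot m\to n$ put $\alpha^\sharp=(\ev_x\ot\id_m)(\id_{\bar x}\ot\alpha^\dagger):\bar x\ot n\to m$. The map $\alpha\mapsto\alpha^\sharp$ is anti-unitary, and $\alpha^{\sharp\sharp}=\alpha$.

\begin{lemma}
\label{eta formula}
Let $m,n\in\Irr(\A_{ij})$. The restriction of $\eta_{m\bt n}$ to $\Theta(x)\ot(m\bt n)$ is
\[
\sqrt{d_x}\,\sum_\alpha\alpha\bt\alpha^\sharp,
\]
where $\alpha$ runs through an orthonormal basis of $\Hom(x\ot m,\,n)$. In particular,
\begin{equation}
\label{eta v}
\eta_{m\bt n}\,(v_i\ot\id)=\delta_{mn}\,d_m^{-1}\,\id.
\end{equation}
\end{lemma}
\begin{proof}
By the definition of $\beta$ we have $\Psi(\eta_{m\bt n})=\Psi(\id\ot v_j^\dagger)=\id_n\ot\ev_m$. Let $\alpha':x\to n\bar m$ be the rotation of $\alpha$. Then $\alpha=(\id_n\ot\ev_m)(\alpha'\ot\id_m)$ and $(\alpha^\sharp)^\flat=\alpha'^{\,\dagger}$. So $\Psi$ sends the proposed expression, summed over $x$, to
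\[
(\id_n\ot\ev_m)\Big(\sum_{x,\alpha}d_x\,\alpha'\alpha'^{\,\dagger}\ot\id_m\Big)=\id_n\ot\ev_m.
\]
This proves the formula. For $x=\be_i$ the basis is empty if $m\neq n$, and consists of $d_m^{-1/2}\id_m$ if $m=n$.
\end{proof}

Define $\beta^k_U:s^k(U)\ot\Theta_j^{\ot k}\to\Theta_i^{\ot k}\ot U$ and $\eta_U^k:\Theta_i^{\ot k}\ot U\to s^k(U)$ by $\beta_U^0=\eta^0_U=\id_U$ and
\[
\beta_U^{k+1}=(\id\ot\beta_U)(\beta^k_{s(U)}\ot\id),\qquad\eta_U^{k+1}=\eta^k_{s(U)}\,(\id\ot\eta_U).
\]
The morphisms $\beta^k_U$ are unitary and natural, and they satisfy \eqref{multiplicative} with $s^k$ in place of $s$. Moreover,
\begin{equation}
\label{eta k}
\eta^k_U=(\id\ot v_j^{\ot k})^\dagger\,(\beta_U^k)^\dagger.
\end{equation}

For $x\in\Irr(\A_{ii})$ consider the isometry
\begin{equation}
\iota_x=d_x^{-1}\,(\coev_x\ot\id_x)\bt(\id_{\bar x}\ot\coev_x):\ x\bt\bar x\to x\bar xx\bt\bar xx\bar x.
\end{equation}
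Its target is $\Theta(x)\ot\Theta(\bar x)\ot\Theta(x)$. The sum of the $\iota_x$ over $x\neq\be_i$ is an isometry $\iota:\Theta_i^\circ\to(\Theta_i^\circ)^{\ot3}$.

The next lemma is the cubic relation. Its point is that $\iota$ does not depend on $j$ or $m$.

\begin{lemma}
\label{cubic}
Let $m\in\Irr(\A_{ij})$ and $U=m\bt m$. Then
\begin{equation}
\label{cubic relation}
\eta_U^3\,(\iota_x\ot\id_U)=d_m^{-2}\,\eta_U\qquad\text{on }\Theta(x)\ot U.
\end{equation}
\end{lemma}
\begin{proof}
Let $\alpha,\gamma,\varepsilon$ run through one orthonormal basis of $\Hom(x\ot m,\,m)$. By Lemma~\ref{eta formula}, the restriction of $\eta_U$ to $\Theta(\bar x)\ot U$ is $\sqrt{d_x}\sum_\gamma\gamma^\sharp\bt\gamma$. So the restriction of $\eta^3_U$ to $\Theta(x)\ot\Theta(\bar x)\ot\Theta(x)\ot U$ is
\begin{equation}
\label{eta3}
d_x^{3/2}\sum_{\alpha,\gamma,\varepsilon}\big[\alpha\,(\id_x\ot\gamma^\sharp)(\id_{x\bar x}\ot\varepsilon)\big]\bt\big[\alpha^\sharp\,(\id_{\bar x}\ot\gamma)(\id_{\bar xx}\ot\varepsilon^\sharp)\big].
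\end{equation}
Since $m$ is simple, the zigzag identities give
\begin{align}
\label{contract 1}
\alpha\,(\id_x\ot\gamma^\sharp)(\coev_x\ot\id_m)&=\alpha\gamma^\dagger=\delta_{\alpha\gamma}\,d_m^{-1}\,\id_m,\\
\label{contract 2}
\alpha^\sharp\,(\id_{\bar x}\ot\gamma)(\ev^\dagger_x\ot\id_m)&=\alpha^\sharp(\gamma^\sharp)^\dagger=\delta_{\alpha\gamma}\,d_m^{-1}\,\id_m.
\end{align}
Compose \eqref{eta3} with $d_x\,\iota_x\ot\id_U$. By \eqref{contract 1}, the first bracket becomes $\delta_{\alpha\gamma}d_m^{-1}\varepsilon$ and the second becomes $\delta_{\gamma\varepsilon}d_m^{-1}\alpha^\sharp$. Thus the left side of \eqref{cubic relation} equals $d_m^{-2}\sqrt{d_x}\sum_\alpha\alpha\bt\alpha^\sharp$.
\end{proof}

For odd $r$ define isometries $\iota^{(r)}:\Theta_i^\circ\to(\Theta_i^\circ)^{\ot r}$ by $\iota^{(1)}=\id$ and $\iota^{(r+2)}=(\iota\ot\id)\,\iota^{(r)}$. Let $S\subset\{1,\dots,k\}$ have odd cardinality $r$. Define
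\[
\iota_S:\Theta_i^\circ\to\Theta_i^{\ot k}
\]
by applying $\iota^{(r)}$, placing the $r$ factors in the positions from $S$, and inserting $v_i$ in all other positions. The $\iota_S$ are isometries with mutually orthogonal ranges.

\begin{corollary}
\label{independent of S}
Let $U\in\Irr(\B_{ij})$. The morphism $\eta_U^k(\iota_S\ot\id_U)$ is the same for all proper subsets $S\subset\{1,\dots,k\}$ of odd cardinality.
\end{corollary}
\begin{proof}
Let $U=m\bt n$. If $m\neq n$, the morphism is zero by \eqref{eta v}, because some position is occupied by $v_i$. Let $m=n$ and $|S|=r$. The $k-r$ insertions of $v_i$ contribute the factor $d_m^{r-k}$ by \eqref{eta v}. The $(r-1)/2$ applications of $\iota$ contribute $d_m^{1-r}$ by Lemma~\ref{cubic}. So the morphism is the restriction of $d_m^{1-k}\eta_U$ to $\Theta_i^\circ\ot U$.
\end{proof}

\section{States associated to module categories}
\label{states section}

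Let $E_k$ be the set of families $Z=(Z_i)_{i\in I}$, with $Z_i\in\End(\Theta_i^{\ot k})$, such that
\begin{equation}
\label{central}
\beta_U^k\,(\id\ot Z_j)=(Z_i\ot\id)\,\beta^k_U\qquad\text{for all }i,j\in I\text{ and }U\in\B_{ij}.
\end{equation}
This is a finite-dimensional $C^*$-algebra, and $E_0=\mathbb{C}$. By \eqref{central} the number $\Tr(Z_i)$ is independent of $i$. It defines a faithful positive trace $\Tr_k$ on $E_k$. The map $Z\mapsto Z\ot\id:=(Z_i\ot\id_{\Theta_i})_i$ embeds $E_k$ in $E_{k+1}$.

We use the averaging procedure familiar from the study of Drinfeld centers \cite{Mu}. For $T\in\End(\Theta_j^{\ot k})$ and $U\in\B_{ij}$ put
\[
A_U(T)=\Tr_U\big(\beta_U^k\,(\id\ot T)\,(\beta_U^k)^\dagger\big),\qquad
\EE(T)_i=D^{-2}\sum_{U\in\Irr(\B_{ij})}d_U\,A_U(T).
\]

\begin{lemma}
\label{averaging}
For $T\in\End(\Theta_j^{\ot k})$ the following hold:
\begin{enumerate}
\item[(i)] $\EE(T)\in E_k$,
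\item[(ii)] $\Tr_k(\EE(T)Z)=\Tr(TZ_j)$ for all $Z\in E_k$,
\item[(iii)] $\EE(T\ot\id_{\Theta_j})=\EE(T)\ot\id$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Put $Z=\EE(T)$. Naturality and multiplicativity of $\beta^k$ give $A_{U\oplus U'}=A_U+A_{U'}$ and $A_{V\ot U}=A_VA_U$. By \eqref{regular} it follows that $A_V(Z_l)=d_VZ_i$ for $V\in\B_{il}$. Expanding the square of the norm, we get
\[
\big\|\beta_V^k(\id\ot Z_l)(\beta_V^k)^\dagger-Z_i\ot\id\big\|^2=d_V\big(\|Z_l\|^2-\|Z_i\|^2\big).
\]
The left side is non-negative for all $i$ and $l$. So all the norms $\|Z_i\|$ are equal, and the left side vanishes.

(ii) By \eqref{central} we have $\Tr(A_U(T)Z_i)=d_U\Tr(TZ_j)$. Now use $\sum_Ud_U^2=D^2$.

(iii) Naturality of $\beta$ with respect to $\coev_U$, together with \eqref{multiplicative}, gives
\[
(\beta_U^\dagger\ot\id_{\bar U})(\id_{\Theta_i}\ot\coev_U)=(\id_{s(U)}\ot\beta_{\bar U})(\coev_{s(U)}\ot\id_{\Theta_i}).
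\]
Substitute this identity and its adjoint in the partial trace defining $A_U(T\ot\id)$. The unitary $\beta_{\bar U}$ cancels against its adjoint, and we obtain $A_U(T\ot\id)=A_{s(U)}(T)\ot\id$. It remains to sum over $U$.
\end{proof}

For $j\in I$ define a state $\omega_j$ on $\bigcup_kE_k$ by
\[
\omega_j(Z)=(v_j^{\ot k})^\dagger\,Z_j\,v_j^{\ot k},\qquad Z\in E_k.
\]
Put $p_j=v_jv_j^\dagger$. By Lemma~\ref{averaging}, the density of $\omega_j$ on $E_k$ is $\rho_{j,k}=\EE(p_j^{\ot k})$. By \eqref{eta k},
\begin{equation}
\label{density}
(\rho_{j,k})_i=D^{-2}\sum_{U\in\Irr(\B_{ij})}d_U\,\Tr_U\big((\eta_U^k)^\dagger\eta_U^k\big).
\end{equation}

\begin{proposition}
\label{overlap}
For $k\geq1$ we have
\[
\Tr_k(\rho_{i,k}\,\rho_{j,k})=D^{-2}\sum_{m\in\Irr(\A_{ij})}d_m^{\,4-2k}.
\]
As $k\to\infty$ this tends to $\delta_{ij}\,a_i/D^2$.
\end{proposition}
\begin{proof}
The left side is $\omega_i(\rho_{j,k})=D^{-2}\sum_Ud_U\|\eta_U^k(v_i^{\ot k}\ot\id_U)\|^2$. By \eqref{eta v} only the objects $U=m\bt m$ contribute. For these, $d_U=d_m^2$ and the morphism inside the norm is $d_m^{-k}\id_U$. The limit is given by \eqref{invertibles}.
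\end{proof}

\section{Size of the categorical Lagrangian Grassmannian}
\label{Grassmannian section}

Consider the state
\[
\omega=\sum_{i\in I}w_i\,\omega_i,\qquad w_i=\frac{D}{a_i\,\mu(\A)}.
\]
Let $\rho_k=\sum_iw_i\rho_{i,k}$ be its density on $E_k$, and let $\Pi_k$ be the support of $\rho_k$. For $k\geq1$ put
\begin{equation}
t_k=\max_{i\in I}\ \Tr\big((\Pi_{k+1})_i\,(p_i^{\ot k}\ot\id_{\Theta_i})\big).
\end{equation}

\begin{lemma}
\label{mass and t}
We have $\mu(\A)\leq\liminf_{n\to\infty}t_1t_2\cdots t_n$.
\end{lemma}
\begin{proof}
By Proposition~\ref{overlap}, the numbers $\Tr_n(\rho_n^2)$ tend to $D^{-2}\sum_iw_i^2a_i=(D\mu(\A))^{-1}$. Apply Proposition~\ref{entropy}. The factor with $k=0$ is $\Tr_1(\Pi_1)\leq D$. For $k\geq1$, parts (iii) and (ii) of Lemma~\ref{averaging} give
\[
\Tr_{k+1}\big(\Pi_{k+1}(\rho_k\ot\id)\big)=\sum_iw_i\Tr\big((\Pi_{k+1})_i\,(p_i^{\ot k}\ot\id)\big)\leq t_k.\qedhere
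\]
\end{proof}

\begin{proposition}
\label{local bound}
For $k\geq1$ we have $t_k\leq1+\dfrac{D-1}{2^k-1}$.
\end{proposition}
\begin{proof}
Fix $i$ and write $\Pi=(\Pi_{k+1})_i$. Let $\mathcal{S}$ be the set of proper subsets of $\{1,\dots,k+1\}$ of odd cardinality. Then $|\mathcal{S}|\geq2^k-1$ and $\{k+1\}\in\mathcal{S}$. Put $\sigma=\iota_{\{k+1\}}$. Since $p_i^{\ot k}\ot\id=p_i^{\ot(k+1)}+\sigma\sigma^\dagger$, we have
\begin{equation}
\label{split}
\Tr\big(\Pi\,(p_i^{\ot k}\ot\id)\big)\leq1+\|\Pi\sigma\|^2.
\end{equation}

Let $S\in\mathcal{S}$. By \eqref{density} and Corollary~\ref{independent of S}, we have $(\rho_{j,k+1})_i\,(\iota_S-\sigma)=0$ for every $j$. The support $\Pi_{k+1}$ is a polynomial in $\rho_{k+1}$ without constant term, so $\Pi\iota_S=\Pi\sigma$. The isometries $\iota_S$ have orthogonal ranges, and $\Theta_i^\circ$ has dimension $D-1$. Therefore
\[
\|\Pi\sigma\|^2=\Big\|\Pi\,\frac1{|\mathcal{S}|}\sum_{S\in\mathcal{S}}\iota_S\Big\|^2\leq\Big\|\frac1{|\mathcal{S}|}\sum_{S\in\mathcal{S}}\iota_S\Big\|^2=\frac{D-1}{|\mathcal{S}|}.\qedhere
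\]
\end{proof}

Combining Lemma~\ref{mass and t} and Proposition~\ref{local bound}, we obtain the first half of Theorem~\ref{main bound}.

\begin{theorem}
\label{mass bound}
For a unitary fusion category $\A$ of dimension $D$ we have $\mu(\A)\leq\bb(D)$.
\end{theorem}

We now show that only one Morita class comes close to this bound. Call $x\in\Irr(\A_{ii})$ {\em elementary} if it generates a fusion subcategory equivalent to $\Vec$ or to $\Vec_{\mathbb{Z}/2\mathbb{Z}}$ with the trivial associator.

\begin{lemma}
\label{few elementary}
If $\A_{ii}$ is not equivalent to $\Vec_{\FF_2^r}$ for any $r$, then it has at most $7D/8$ elementary objects.
\end{lemma}
\begin{proof}
Let $G=\Inv(\A_{ii})$. Suppose there is a non-invertible simple object $y$. Its stabilizer in $G$ has order at most $d_y^2$. So the $G$-orbit of $y$ contributes at least $|G|$ to $D$, and $|G|\leq D/2$.

It remains to consider $\A_{ii}=\Vec_G^\xi$, where $\xi$ is a $3$-cocycle. If $G$ is not an elementary Abelian $2$-group, it is classical that at most $3|G|/4$ of its elements satisfy $g^2=1$.

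Let $G=\FF_2^r$. The group $H^3(G,\mathbb{C}^\times)$ has an $\FF_2$-basis consisting of the cocycles $(x,y,z)\mapsto(-1)^{x_ay_bz_c}$ with $a=b=c$, or $a<b=c$, or $a<b<c$, see \cite{GMN}. So a non-trivial class has a representative with $\xi(x,x,x)=(-1)^{P(x)}$, where $P$ is a non-zero Boolean polynomial of degree at most $3$. Such a polynomial takes the value $1$ on at least $1/8$ of the points. At these points the restriction of $\xi$ to $\langle x\rangle$ is non-trivial.
\end{proof}

\begin{lemma}
\label{short relation}
If $x\in\Irr(\A_{ii})$ is not elementary, then there is a morphism $\iota'_x:\Theta(x)\to(\Theta_i^\circ)^{\ot3}$ with $\|\iota_x'\|^2\leq\frac34d_x^2$ such that \eqref{cubic relation} holds with $\iota'_x$ in place of $\iota_x$, for all $j$ and $m$.
\end{lemma}
\begin{proof}
Suppose first that $x$ is not invertible, so that $d_x^2\geq2$. The isometry
\[
\tilde\iota_x=d_x^{-1}(\id_x\ot\ev_x^\dagger)\bt(\ev_x^\dagger\ot\id_{\bar x})
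\]
satisfies \eqref{cubic relation}, by \eqref{eta3} and \eqref{contract 2}. The zigzag identities give $\iota_x^\dagger\tilde\iota_x=d_x^{-2}\,\id$. Hence $\iota'_x=\frac12(\iota_x+\tilde\iota_x)$ has $\|\iota'_x\|^2=\frac12(d_x^2+1)\leq\frac34d_x^2$.

Suppose next that $x$ is invertible and $x\not\cong\bar x$. Put
\[
\tilde\iota_x=\id_{\Theta(x)}\ot(\coev_x\bt\ev_x^\dagger):\Theta(x)\to\Theta(x)\ot\Theta(x)\ot\Theta(\bar x).
\]
By \eqref{contract 1} and \eqref{contract 2}, we have $\eta_U^3(\tilde\iota_x\ot\id)=c\,d_m^{-2}\eta_U$ on $\Theta(x)\ot U$, where $c=\dim\Hom(x\ot m,\,m)\in\{0,1\}$. If $c=0$ then $\eta_U$ vanishes on $\Theta(x)\ot U$. So $\tilde\iota_x$ satisfies \eqref{cubic relation} in both cases. Its range is orthogonal to that of $\iota_x$, and we again take $\iota'_x=\frac12(\iota_x+\tilde\iota_x)$.

In the remaining case $x$ is invertible of order $2$, and the subcategory it generates has a non-trivial associator. This subcategory has no module category of rank one. So $x\ot m\not\cong m$ for every simple $m$, and $\eta_U$ vanishes on $\Theta(x)\ot U$. We take $\iota'_x=0$.
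\end{proof}

\begin{theorem}
\label{stability}
Let $n\geq10$ and let $\A$ be a unitary fusion category of dimension at most $2^n$. If $\A$ is not Morita equivalent to $\Vec_{\FF_2^r}$ for any $r$, then
\[
\mu(\A)\leq8.3\cdot0.991^{\,n-9}\,\ell_n.
\]
\end{theorem}
\begin{proof}
Let $10\leq k\leq n$, and keep the notation of the proof of Proposition~\ref{local bound}. Let $\mathcal{S}'\subset\mathcal{S}$ consist of the sets with at least three elements. Then $|\mathcal{S}'|\geq2^k-k-2$.

Define $\iota':\Theta_i^\circ\to(\Theta_i^\circ)^{\ot3}$ to be $\iota_x$ on $\Theta(x)$ if $x$ is elementary, and $\iota_x'$ otherwise. By Lemmas~\ref{few elementary} and~\ref{short relation},
\[
\|\iota'\|^2\leq D-\tfrac14\cdot\tfrac18D=\tfrac{31}{32}D.
\]
For $S\in\mathcal{S}'$ define $\iota'_S$ in the same way as $\iota_S$, but with the first application of $\iota$ replaced by $\iota'$. These morphisms have orthogonal ranges, and $\|\iota_S'\|=\|\iota'\|$. The proof of Corollary~\ref{independent of S} applies to them, so $\Pi\iota'_S=\Pi\sigma$.

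Averaging over $\mathcal{S}'$ and using \eqref{split}, we get
\[
t_k\leq1+\frac{31}{32}\cdot\frac{2^n}{2^k-k-2}\leq1+0.981\cdot2^{n-k}\leq0.991\,(1+2^{n-k}).
\]
For the other values of $k$ use Proposition~\ref{local bound} and \eqref{factor}. The result follows from Lemmas~\ref{mass and t} and~\ref{estimates}(i).
\end{proof}

\begin{corollary}
The statements of Theorem~\ref{main extremal} about $\LL(\A)$ hold.
\end{corollary}
\begin{proof}
The first bound follows from Theorem~\ref{mass bound} and Lemma~\ref{estimates}(i). Let $n\geq250$. If $\A$ is Morita equivalent to $\Vec_{\FF_2^r}$, then $r\leq n$ and $|\LL(\A)|=\ell_r$. Otherwise $|\LL(\A)|<\ell_n$ by Theorem~\ref{stability}, since $8.3\cdot0.991^{241}<0.95$.
\end{proof}

\section{Orders of Brauer-Picard groups}
\label{BrPic section}

Let $\C$ be a non-degenerate braided fusion category. By \cite{ENO2}, the group $\Aut^{br}(\C)$ is isomorphic to the group $\Pic(\C)$ of equivalence classes of invertible $\C$-module categories. An invertible module category is indecomposable, and its category of module endofunctors is equivalent to $\C$. So for unitary $\C$ we have
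\begin{equation}
\label{Pic and mass}
|\Aut^{br}(\C)|\leq\frac{|\Inv(\C)|}{\dim(\C)}\,\mu(\C)\leq\mu(\C).
\end{equation}

For a non-degenerate quadratic space $(V,q)$ over $\FF_2$, let $\C(V,q)$ be the pointed braided category associated to the form $(-1)^q$. Its group of braided autoequivalences is $O(V,q)$.

\begin{theorem}
\label{braided bound}
Let $\C$ be a unitary non-degenerate braided fusion category.
\begin{enumerate}
\item[(i)] We have $|\Aut^{br}(\C)|\leq\frac{|\Inv(\C)|}{\dim(\C)}\,\bb(\dim(\C))$.
\item[(ii)] Let $\dim(\C)\leq4^n$ with $n\geq250$. Then either $\C\cong\C(V,q)$ for some $(V,q)$, or $|\Aut^{br}(\C)|<\frac12|O^+_{2n}(\FF_2)|$.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (i) follows from \eqref{Pic and mass} and Theorem~\ref{mass bound}.

Suppose that $\C$ is Morita equivalent to some $\Vec_{\FF_2^r}$. Then $\C$ is a non-degenerate braided subcategory of $\Z(\C)\cong\Z(\Vec_{\FF_2^r})$, so it has the form $\C(V,q)$. Otherwise \eqref{Pic and mass}, Theorem~\ref{stability}, and Lemma~\ref{estimates}(ii) give
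\[
|\Aut^{br}(\C)|\leq40\cdot0.991^{\,2n-9}\,|O^+_{2n}(\FF_2)|.
\]
Since $40\cdot0.991^{491}<\frac12$, this proves (ii).
\end{proof}

\begin{corollary}
The statements of Theorems~\ref{main bound} and~\ref{main extremal} about $\BrPic(\A)$ hold.
\end{corollary}
\begin{proof}
The center $\Z(\A)$ is non-degenerate, has dimension $D^2$, and is unitary \cite{Mu,Ga}. By \eqref{BrPic iso} and Theorem~\ref{braided bound}(i), we have $|\BrPic(\A)|\leq\bb(D^2)$. For $D\leq2^n$ this is at most $40\,|O^+_{2n}(\FF_2)|$ by Lemma~\ref{estimates}.

Let $n\geq250$, and suppose that $|\BrPic(\A)|\geq\frac12|O^+_{2n}(\FF_2)|$. Then $\Z(\A)\cong\C(V,q)$ by Theorem~\ref{braided bound}(ii). The center contains a Lagrangian algebra, and the support of this algebra is a Lagrangian subspace of $V$ \cite{DMNO}. So $q$ is split, and $\Z(\A)\cong\Z(\Vec_{\FF_2^r})$ for some $r\leq n$. By \cite{ENO3} this means that $\A$ is Morita equivalent to $\Vec_{\FF_2^r}$. Hence $\BrPic(\A)\cong O^+_{2r}(\FF_2)$, and the result follows.
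\end{proof}

\begin{remark}
We did not try to optimize the threshold $250$, and we do not know whether any threshold is needed for the inequalities. The proofs use positivity in an essential way. We do not know whether Theorem~\ref{main bound} holds for all fusion categories.
\end{remark}

\section{Intermediate subfactors}
\label{subfactor section}

Let $N\subset M$ be as in Theorem~\ref{main subfactor}. We work in the $C^*$-$2$-category of bimodules of finite index, with standard duality morphisms. Let $\kappa$ be the $N$-$M$-bimodule $L^2(M)$. It is simple, since the inclusion is irreducible. Put
\[
H_r=\Hom(\be,\,(\kappa\bar\kappa)^{\ot r}).
\]
An element of $H_r$ is pictured as a disc with $2r$ strings. We number the regions between the strings by $\mathbb{Z}/2r\mathbb{Z}$, with region $t$ lying between strings $t$ and $t+1$. Rotation by two strings is a unitary operator on $H_r$. The space $H:=H_2$ is identified with $\End(\kappa\bar\kappa)=N'\cap M_1$. Its dimension $d$ is at most $[M:N]$, see \cite{ILP}.

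Let $J:H\ot H\to H_3$ join the last string of the first disc to the first string of the second disc by $\ev_\kappa$. Since $\End(\kappa)=\mathbb{C}$, we have $J^\dagger J=d_\kappa^{-1}\id$.

We recall the description of intermediate subfactors by doubled strings \cite{Bi,BJ}. An intermediate subfactor $P$ gives a factorization $\kappa=\kappa_1\kappa_2$ into a simple $N$-$P$-bimodule and a simple $P$-$M$-bimodule. Write
\[
a=\bar\kappa_1\kappa_1=\be\oplus a^\circ,\qquad b=\kappa_2\bar\kappa_2=\be\oplus b^\circ.
\]
Since $\Hom(\be,\,ab)\cong\End(\kappa)=\mathbb{C}$, we have
\begin{equation}
\label{no invariants}
\Hom(\be,\,a^\circ)=\Hom(\be,\,b^\circ)=\Hom(\be,\,a^\circ b^\circ)=\Hom(\be,\,b^\circ a^\circ)=0.
\end{equation}

A rotation identifies $H_r$ with $\Hom(\be,\,(ba)^{\ot r})$, with one tensor factor for each region. Let $\pi_t$ be the projection of $H_r$ given by projecting the factor in region $t$ onto $\be$. The $\pi_t$ commute with each other, and rotation by two strings shifts their indices by $2$.

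The range of $\prod_t\pi_t$ is spanned by the vector $c_r^P$ that has a single cup in every region. This vector is invariant under rotation by two strings. The zigzag identities give
\begin{equation}
\label{exchange}
J(c_2^P\ot c_2^P)=c_3^P.
\end{equation}
The unit vector $v_P=c_2^P/\|c_2^P\|\in H$ is proportional to the Jones projection onto $L^2(P)$. So the vectors $v_P$ for distinct $P$ are not proportional.

Let $\mathcal{P}$ be the set of intermediate subfactors, which is finite by \cite{W}. Let $Y_k\subset H^{\ot k}$ be the span of the vectors $v_R^{\ot k}$, $R\in\mathcal{P}$. Fix $P\in\mathcal{P}$. Let $p$ be the projection of $H$ onto $\mathbb{C}v_P$, and let $p^\perp=1-p$.

\begin{lemma}
\label{two copies}
For $u\in Y_2$ we have $\|(p^\perp\ot p)u\|\leq\|(p^\perp\ot p^\perp)u\|$.
\end{lemma}
\begin{proof}
Use the projections $\pi_t$ associated to $P$. By \eqref{no invariants}, on $H$ we have $\pi_1\pi_2=\pi_2\pi_3=p$. Under $J$, regions $1,2$ of the first disc become regions $1,2$, and regions $2,3$ of the second disc become regions $4,5$. Hence
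\[
\pi_1\pi_2\,J=J(p\ot1),\qquad\pi_4\pi_5\,J=J(1\ot p).
\]

Put $z=\sqrt{d_\kappa}\,Ju$. For $S\subset\mathbb{Z}/6\mathbb{Z}$ put
\[
z_S=\prod_{t\in S}(1-\pi_t)\prod_{t\notin S}\pi_t\;z.
\]
Equation \eqref{exchange} holds for every $R\in\mathcal{P}$, so $z$ is invariant under rotation by two strings. Therefore $\|z_{S\pm2}\|=\|z_S\|$.

The number $\|(p^\perp\ot p^\perp)u\|^2$ is the sum of $\|z_S\|^2$ over the sets $S$ meeting both $\{1,2\}$ and $\{4,5\}$. The number $\|(p^\perp\ot p)u\|^2$ is the sum over the sets $S\subset\{0,1,2,3\}$ meeting $\{1,2\}$.

Consider a set $S$ of the second kind with $z_S\neq0$. By \eqref{no invariants} it contains $\{0,2\}$ or $\{1,3\}$. If it contains $\{0,2\}$, assign to it the set $S+2$, which contains $\{2,4\}$ and does not contain $1$. Otherwise assign to it $S-2$, which contains $\{5,1\}$. This assignment is injective, preserves $\|z_S\|$, and produces sets of the first kind.
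\end{proof}

\begin{proof}[Proof of Theorem~\ref{main subfactor}]
Let $k\geq0$ and $u\in Y_{k+1}$. For $S\subset\{1,\dots,k+1\}$, let $u_S$ be obtained from $u$ by applying $p^\perp$ in the positions from $S$ and $p$ in the others.

Let $i\in S$ and $j\notin S$. With respect to the positions $i,j$, the vector $u$ lies in $Y_2\ot H^{\ot(k-1)}$. This remains true after applying projections in the other positions. So Lemma~\ref{two copies} gives $\|u_S\|\leq\|u_{S\cup\{j\}}\|$. Since $u$ is a symmetric tensor, all the $u_{\{i\}}$ have the same norm. Summing over non-empty $S$, we obtain
\[
\|u\|^2\geq(2^{k+1}-1)\,\|u_{\{k+1\}}\|^2.
\]

Let $\Pi_{k+1}$ be the projection onto $Y_{k+1}$. We have shown that $(p^{\ot k}\ot p^\perp)\Pi_{k+1}$ has operator norm at most $(2^{k+1}-1)^{-1/2}$. Its rank is at most $d-1$. Hence, for every $P$,
\begin{equation}
\label{subfactor local}
\Tr\big(\Pi_{k+1}(p^{\ot k}\ot1)\big)\leq1+\frac{d-1}{2^{k+1}-1}.
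\end{equation}

Apply Proposition~\ref{entropy} to the algebras $\End(H^{\ot k})$, with the usual traces, and to the densities
\[
\rho_k=|\mathcal{P}|^{-1}\sum_{R\in\mathcal{P}}(v_Rv_R^\dagger)^{\ot k}.
\]
The support of $\rho_k$ is the projection onto $Y_k$. By \eqref{subfactor local}, we get $1/\Tr(\rho_n^2)\leq\bb(d)$ for all $n$. On the other hand,
\[
\Tr(\rho_n^2)=|\mathcal{P}|^{-2}\sum_{R,R'\in\mathcal{P}}|\langle v_R,v_{R'}\rangle|^{2n}
\]
tends to $1/|\mathcal{P}|$. Thus $|\mathcal{P}|\leq\bb(d)$.
\end{proof}

\begin{remark}
The proof uses only the $2$-category of bimodules. It shows that a connected Q-system $Q$ in any unitary tensor category has at most $\bb(\dim\End(Q))$ sub-Q-systems. By the Galois correspondence of \cite{ILP}, a Kac algebra of dimension $d$ has at most $\bb(d)$ left coideal $*$-subalgebras.
\end{remark}

\section{Examples: algebras, tensor functors, and extensions}
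\label{examples section}

In this section $\A$ is a unitary fusion category of dimension $D$.

\begin{example}
A connected separable algebra in $\A$ is the internal endomorphism algebra of a simple object of an indecomposable module category \cite{O}. Such a module category has at most $D$ simple objects. So $\A$ contains at most $D\,\bb(D)$ connected separable algebras, up to isomorphism. If $\A$ is braided, this bounds the number of connected \'etale algebras.
\end{example}

\begin{example}
Fiber functors on $\A$ correspond to module categories of rank one, so there are at most $\bb(D)$ of them. In particular, a Kac algebra of dimension $D$ has at most $\bb(D)$ Drinfeld twists up to gauge equivalence.

More generally, let $\A'$ be a unitary fusion category of dimension $D'$. A tensor functor $\A\to\A'$ makes $\A'$ an indecomposable module category over $\A\bt(\A')^{\mathrm{op}}$. The functor is recovered from this module category and its object $\be$. Hence there are at most $D'\,\bb(DD')$ isomorphism classes of tensor functors $\A\to\A'$. This is a quantitative form of Ocneanu rigidity for functors.
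\end{example}

\begin{example}
Let $G$ be a cyclic group of order $r$. By \cite{ENO2}, a $G$-extension of $\A$ is determined by a homomorphism $G\to\BrPic(\A)$ and by elements of torsors over $H^2(G,\Inv(\Z(\A)))$ and $H^3(G,\mathbb{C}^\times)$. The first cohomology group has order at most $D^2$, and the second has order $r$. So $\A$ has at most $rD^2\,\bb(D^2)$ extensions by $G$.
\end{example}

\begin{example}
Let $\A=\Vec_G$ for a finite group $G$. Indecomposable module categories correspond to conjugacy classes of pairs $(K,\psi)$, where $K\subset G$ is a subgroup and $\psi\in H^2(K,\mathbb{C}^\times)$. The group of module autoequivalences has order $[K:[K,K]]\cdot[G_{K,\psi}:K]$, where $G_{K,\psi}$ is the stabilizer of the pair \cite{GN}. So Theorem~\ref{mass bound} becomes
\[
\sum_{K\subset G}|[K,K]|\cdot|H^2(K,\mathbb{C}^\times)|\leq\bb(|G|).
\]
For $G=\FF_2^n$ the left side is $\ell_n\geq2^{n(n-1)/2}$, and $|\BrPic(\Vec_G)|\geq2^{2n^2-n}$. By Lemma~\ref{estimates}(iii), both bounds in Theorem~\ref{main bound} are therefore sharp up to a constant factor.
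\end{example}

\begin{thebibliography}{DMNO}

\bibitem[BBS]{BBS} S.~Baaj, E.~Blanchard, G.~Skandalis, {\em Unitaires multiplicatifs en dimension finie et leurs sous-objets}, Ann. Inst. Fourier \textbf{49} (1999).

\bibitem[BDLR]{BDLR} K.~C.~Bakshi, S.~Das, Z.~Liu, Y.~Ren, {\em An angle between intermediate subfactors and its rigidity}, Trans. Amer. Math. Soc. \textbf{371} (2019).

\bibitem[Ba]{Ba} A.~Barbar, {\em Automorphism-weighted ensembles from TQFT gravity}, arXiv:2511.04311.

\bibitem[BFRS]{BFRS} T.~Barmeier, J.~Fuchs, I.~Runkel, C.~Schweigert, {\em Module categories for permutation modular invariants}, Int. Math. Res. Not. (2010).

\bibitem[Bi]{Bi} D.~Bisch, {\em A note on intermediate subfactors}, Pacific J. Math. \textbf{163} (1994).

\bibitem[BJ]{BJ} D.~Bisch, V.~Jones, {\em Algebras associated to intermediate subfactors}, Invent. Math. \textbf{128} (1997).

\bibitem[BPS]{BPS} A.~Borovik, L.~Pyber, A.~Shalev, {\em Maximal subgroups in finite and profinite groups}, Trans. Amer. Math. Soc. \textbf{348} (1996).

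\bibitem[CGGH]{CGGH} S.~Carpi, T.~Gaudio, L.~Giorgetti, R.~Hillier, {\em Haploid algebras in $C^*$-tensor categories and the Schellekens list}, Comm. Math. Phys. \textbf{402} (2023).

\bibitem[DMNO]{DMNO} A.~Davydov, M.~M\"uger, D.~Nikshych, V.~Ostrik, {\em The Witt group of non-degenerate braided fusion categories}, J. Reine Angew. Math. \textbf{677} (2013).

\bibitem[ENO1]{ENO1} P.~Etingof, D.~Nikshych, V.~Ostrik, {\em On fusion categories}, Ann. of Math. \textbf{162} (2005).

\bibitem[ENO2]{ENO2} P.~Etingof, D.~Nikshych, V.~Ostrik, {\em Fusion categories and homotopy theory}, Quantum Topol. \textbf{1} (2010).

\bibitem[ENO3]{ENO3} P.~Etingof, D.~Nikshych, V.~Ostrik, {\em Weakly group-theoretical and solvable fusion categories}, Adv. Math. \textbf{226} (2011).

\bibitem[EHK]{EHK} M.~Ettinger, P.~H{\o}yer, E.~Knill, {\em The quantum query complexity of the hidden subgroup problem is polynomial}, Inform. Process. Lett. \textbf{91} (2004).

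\bibitem[Ga]{Ga} C.~Galindo, {\em On braided and ribbon unitary fusion categories}, Canad. Math. Bull. \textbf{57} (2014).

\bibitem[GHR]{GHR} C.~Galindo, S.-M.~Hong, E.~Rowell, {\em Generalized and quasi-localizations of braid group representations}, Int. Math. Res. Not. (2013).

\bibitem[GN]{GN} S.~Gelaki, D.~Naidu, {\em Some properties of group-theoretical categories}, J. Algebra \textbf{322} (2009).

\bibitem[GMN]{GMN} C.~Goff, G.~Mason, S.-H.~Ng, {\em On the gauge equivalence of twisted quantum doubles of elementary abelian and extra-special $2$-groups}, J. Algebra \textbf{312} (2007).

\bibitem[GS]{GS} P.~Grossman, N.~Snyder, {\em The Brauer-Picard group of the Asaeda-Haagerup fusion categories}, arXiv:1202.4396.

\bibitem[ILP]{ILP} M.~Izumi, R.~Longo, S.~Popa, {\em A Galois correspondence for compact groups of automorphisms of von Neumann algebras with a generalization to Kac algebras}, J. Funct. Anal. \textbf{155} (1998).

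\bibitem[LP]{LP} S.~Lentner, J.~Priel, {\em A decomposition of the Brauer-Picard group of the representation category of a finite group}, arXiv:1506.07832.

\bibitem[Lo]{Lo} R.~Longo, {\em Conformal subnets and intermediate subfactors}, Comm. Math. Phys. \textbf{237} (2003).

\bibitem[LR]{LR} R.~Longo, J.~Roberts, {\em A theory of dimension}, K-Theory \textbf{11} (1997).

\bibitem[MN]{MN} I.~Marshall, D.~Nikshych, {\em On the Brauer-Picard groups of fusion categories}, arXiv:1603.04318.

\bibitem[Mu]{Mu} M.~M\"uger, {\em From subfactors to categories and topology II}, J. Pure Appl. Algebra \textbf{180} (2003).

\bibitem[NR]{NR} D.~Nikshych, B.~Riepel, {\em Categorical Lagrangian Grassmannians and Brauer-Picard groups of pointed fusion categories}, arXiv:1309.5026.

\bibitem[NS]{NS} M.~Nussbaum, A.~Szko{\l}a, {\em The Chernoff lower bound for symmetric quantum hypothesis testing}, Ann. Statist. \textbf{37} (2009).

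\bibitem[O]{O} V.~Ostrik, {\em Module categories, weak Hopf algebras and modular invariants}, Transform. Groups \textbf{8} (2003).

\bibitem[W]{W} Y.~Watatani, {\em Lattices of intermediate subfactors}, J. Funct. Anal. \textbf{140} (1996).

\end{thebibliography}

\end{document}
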